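# Tight bounds for dynamic dispatching and point location in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dispatching a method with $d$ arguments amounts to finding the smallest of $n$ boxes containing a query point in a $d$-dimensional grid of side $U$. For $d=2$ and near-linear space this takes $\Theta(\log n/\log\log n)$ time, and the known solutions get slower with every further argument. We show that this cost comes from ambiguity. If every call has a most specific method, then for every constant $d$ we can dispatch in $O(\log\log U)$ worst-case time, while methods are inserted in polylogarithmic amortized expected time.

For disjoint boxes we support deletions as well. This gives fully dynamic point location with $O(\log\log U)$ query time in every constant dimension. Both query times are optimal. We also locate a point among static disjoint boxes in optimal $O(\log n)$ time and near-linear space on a pointer machine, again in every constant dimension.

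## 1 Introduction

A language with multi-methods chooses an implementation by looking at the run-time classes of all $d$ arguments of a call. The classes form a tree, and each of the $n$ methods names one class per argument. A call goes to the most specific method whose classes are ancestors of the actual ones.

For $d=1$, doubly logarithmic time is classical [18]. Ferragina et al. [14] recast the general problem as a search among boxes. For $d=2$, Alstrup et al. [2] obtained logarithmic time in linear space. Gawrychowski [15] improved this to $O(\log n/\log\log n)$ and observed that it is optimal in near-linear space, by a result of Pătraşcu [20]. He also asked about updates and about the pointer machine. For general $d$ and polylogarithmic updates, the best query time we know of is Nekrich's $O((\log n/\log\log n)^d)$ [19].

The lower bound uses ambiguous programs, in which some calls have applicable methods but no most specific one. A type checker would normally reject such programs. The unambiguous case has been studied under two other names.

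- In *conflict-free packet classification*, Warkhede et al. [24] achieved $O((\log\log U)^2)$ time for two-dimensional prefix rules over a universe of size $U$.
- For disjoint boxes the problem is *orthogonal point location*. Static queries take $O(\log\log U)$ time in the plane [6]. With $w$-bit words, Chan et al. [7] obtained $O(\log_w n)$ for $d=3$ and $O(\log_w^2 n)$ for $d=4$. Faster solutions are known for space-filling subdivisions with $d\le3$ [7, 10] and for fat boxes [17]. For arbitrary disjoint rectangles under polylogarithmic updates, the best bound we know of is $O(\log n/\log\log n)$ [8]. On a pointer machine, the bound for $d=3$ is $O(\log^{3/2}n)$ [22], or $O(\log n)$ with arithmetic [7]. It grows with $d$.

In Section 3 we dispatch unambiguous methods of any constant arity in $O(\log\log U)$ time. Section 4 adds insertions. Section 5 handles both insertions and deletions of disjoint boxes with the same query time, which as far as we know is new even in the plane. Section 6 treats the pointer machine. In Section 7 we explain why the query times are optimal and why the restrictions on the input are needed.

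We use the framework of tuple space search [23, 24], where one hashes tuples of prefixes and stores markers and precomputed answers. Using one box to rule out all boxes that would cross it appears in [7, 24], and resembles the protocol of Aho et al. [1]. Our main observation is that, in any dimension, a single lookup can dispose of a constant fraction of all tuples of prefix lengths. To deal with overlapping boxes we combine this with iterative reweighting [5, 9] and $\varepsilon$-nets [16]. To deal with deletions we treat the age of a box as one more coordinate of the search.

Our structures take near-linear rather than linear space, and the hidden constants are doubly exponential in $d$.

## 2 Preliminaries

The dimension $d$ is a constant, $[d]=\{1,\dots,d\}$, and $U=2^L$. A *box* is a product $R=R_1\times\dots\times R_d$ of nonempty intervals of $\{0,\dots,U-1\}$. Its *size* is the sum of its side lengths.

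A family of distinct boxes is *conflict-free* if, for every point $q$ lying in some box, one of the boxes containing $q$ is contained in all the others that contain $q$. We call it the *smallest box* of $q$ and denote it by $R^*$. A query asks for $R^*$, or for a report that no box contains $q$. Disjoint families are conflict-free.

Fix a class hierarchy and number its classes in preorder. Subtrees become intervals, so methods become boxes and calls become points. A method applies to a call when its box contains the point, and a more specific method has a box contained in that of a less specific one. Hence a program is unambiguous exactly when its boxes are conflict-free.

Except in Section 6, we use a word RAM with words of $\Omega(L)$ bits. Dictionaries are implemented by dynamic perfect hashing [11], so lookups take constant worst-case time. **All update times are amortized and expected.** Queries are always answered correctly.

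A *dyadic interval of depth $t$* consists of all $L$-bit numbers with a given $t$-bit prefix. Updates will use the following form of a range tree, in which a *range* is a union of $O(1)$ boxes.

**Lemma 1.** *A set of points with a constant number of $O(L)$-bit coordinates can be maintained in $L^{O(1)}$ time per insertion or deletion and $L^{O(1)}$ space per point, with the following operations.*

1. *List the points in a range, with delay $L^{O(1)}$.*
2. *Given a range that from now on only gains points or only loses points, keep an up-to-date bit telling whether it is nonempty. Such a* watch *costs $L^{O(1)}$ time and space in total.*

*Proof.* For every product of dyadic intervals that contains a point, keep the list of its points in a dictionary. A point belongs to $L^{O(1)}$ products, and a range is a disjoint union of $L^{O(1)}$ products. This gives the updates and the first operation.

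A watch registers with each product of its range and counts the nonempty ones. When a product becomes empty or nonempty, it notifies its registered watches. By the assumption on the range, a watch is notified at most once by each product. ∎

## 3 New algorithm

A *cell* is a product of $d$ dyadic intervals. For $a\in\{0,\dots,L\}^d$, let $Q_a(q)$ be the cell containing $q$ whose $i$-th side has depth $a_i$. If $q\in R$, the *type* of $R$ at $q$ is the coordinatewise least $\tau$ with $Q_\tau(q)\subseteq R$. We write $\tau^*$ for the type of $R^*$. There are only $(L+1)^d$ types, and our goal is to perform a kind of binary search among them.

Let $X$ be an interval and $D$ a dyadic interval. We say that $X$ *covers* $D$ if $D\subseteq X$. We say that $X$ *ends at* $D$ if it meets $D$ but does not contain the parent of $D$. At depth zero, meeting $D$ is enough. An interval may both cover $D$ and end at it. Directly from the definitions:

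$$\text{if } X \text{ ends at } D \text{ and } Y \text{ covers } D, \text{ then } X\cap Y \text{ ends at } D. \tag{1}$$

A box has *pattern* $I\subseteq[d]$ at a cell $Q$ if it ends at $Q$ in the coordinates of $I$ and covers $Q$ in all other coordinates. It can have several patterns at the same cell. A box *marks* $Q$ if it has pattern $[d]$ there, and $Q$ is *marked* if some stored box marks it. Finally, define the orthant

$$Z(a,I)=\{\tau:\ \tau_i\ge a_i \text{ for } i\in I,\quad \tau_i\le a_i\text{ for } i\notin I\}.$$

**Lemma 2.**

1. *A box containing $q$ has pattern $I$ at $Q_a(q)$ if and only if its type at $q$ lies in $Z(a,I)$.*
2. *A box marks $O(L^d)$ cells. If it marks $Q$, it marks every cell containing $Q$.*
3. *Two boxes with complementary patterns at the same cell intersect.*
4. *If the stored family is conflict-free and an intersection $W$ of stored boxes marks $Q$, then $Q$ is marked.*

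*Proof.* For the first claim, a side of type $\tau_i$ covers the depth-$a_i$ interval of $q_i$ exactly when $\tau_i\le a_i$, and ends at it exactly when $\tau_i\ge a_i$.

If $X$ ends at an interval $D$ of positive depth, the parent of $D$ contains an endpoint of $X$. So there are at most four such intervals of each depth. Moreover, $X$ ends at all ancestors of $D$. This proves the second claim.

For the third, in each coordinate one box covers the side of the cell and the other meets it.

For the fourth, take a point of $W\cap Q$. Its smallest box meets $Q$ and is contained in $W$, so it marks $Q$. ∎

Our structure is a dictionary of all marked cells. A marked cell $Q$ stores:

- for each $I\subseteq[d]$, a bit telling whether some stored box has pattern $I$ at $Q$;
- an *owner*, which is a stored box containing $Q$. Whenever the smallest box of some point of $Q$ contains $Q$, that box must be the owner.

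In this section and the next we include the whole grid as a dummy box. This keeps the family conflict-free and ensures that $R^*$ exists. A box of minimum size containing $Q$ is then a valid owner. Indeed, if the smallest box of a point of $Q$ contains $Q$, it is contained in every stored box containing $Q$.

To see how the bits help, think of disjoint boxes for a moment and look up $Q_a(q)$. If this cell is not marked, then $\tau^*\notin Z(a,[d])$. If pattern $I$ is absent, then $\tau^*\notin Z(a,I)$. If some box has pattern $I$, no other box can have the complementary pattern. So a lookup disposes of one of three orthants. The next two lemmas show that all three can be made heavy.

Call a list of subsets of $\mathbb Z^d$ *sorted* if, for each coordinate, its sets can be ordered so that all values in each set are at most all values in the next. The order may depend on the coordinate.

**Lemma 3.** *Given $k$ nonempty finite subsets of $\mathbb Z^d$ with positive weights, we can keep at least a $k^{-d}$ fraction of the weight of each so that the resulting list is sorted.*

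*Proof.* It suffices to order one coordinate while keeping a $1/k$ fraction. Scale every set to weight one. Let $v_j(S)$ be the least $v$ such that the points of $S$ with coordinate at most $v$ weigh at least $j/k$, and let $v_0(S)=-\infty$.

For $j=1,\dots,k$, choose an unused set $S$ with the least $v_j(S)$. Keep its points with coordinate in $[v_{j-1}(S),v_j(S)]$. They weigh at least $1/k$. The set $S'$ chosen next keeps only values that are at least $v_j(S')\ge v_j(S)$. ∎

**Lemma 4.** *Let $k=3^{2^d}$. Every sorted list of $k$ nonempty finite subsets of $\mathbb Z^d$ has three members $A,B,C$ such that, for the coordinatewise minimum $a$ of $B$ and some nonempty $I\subseteq[d]$,*

$$B\subseteq Z(a,[d]),\qquad C\subseteq Z(a,I),\qquad A\subseteq Z(a,[d]\setminus I).$$

*Consequently, for every nonempty finite weighted subset of $\mathbb Z^d$ there are $a$ and $I\neq\emptyset$ such that each of these three orthants holds at least a $k^{-d}$ fraction of the weight.*

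*Proof.* Every sequence of $h^2$ numbers has a monotone subsequence of length $h$ [12]. Apply this successively to the positions of the sets in the $d$ orders. We are left with three sets $A,B,C$, where $B$ is in the middle in every order. Let $I$ consist of the coordinates in which $C$ comes last, after exchanging $A$ and $C$ if there are none. The inclusions follow. For the last statement, first apply Lemma 3 to $k$ copies of the set. ∎

Let $\delta>0$ be a fraction that Lemma 4 guarantees in all dimensions up to $d+1$.

When boxes overlap, complementary patterns can coexist. In that case we will replace an orthant by a subproblem of lower dimension. We cannot afford to solve one subproblem per lookup, so we need the following special case of the $\varepsilon$-net theorem [16].

**Lemma 5.** *Suppose each point of a set $T\subseteq\mathbb Z^d$ lies in at least $\alpha t$ members of a list of $t$ orthants, where $\alpha>0$ is a constant. Then we can find, in time polynomial in $t$, a constant number of these orthants that cover $T$.*

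*Proof.* Describe each orthant by $d$ lower and $d$ upper bounds, some of them infinite. Sort the list by each of the $2d$ bounds. Cut each order into consecutive groups of $g=\lceil\alpha t/(4d)\rceil$ orthants, with the last group possibly smaller. Call two orthants equivalent if they share a group in every order, and choose one from each of the $O(1)$ equivalence classes.

Fix $x\in T$. In each order, at most one group is *mixed*, meaning that $x$ satisfies the relevant bound for some but not all of its members. If $g=1$, no group is mixed. Otherwise the mixed groups contain at most $2dg<\alpha t$ orthants in total. So some orthant containing $x$ belongs to no mixed group, and the chosen orthant equivalent to it also contains $x$. ∎

A subproblem is described by a *state* $(F,b)$. It consists of a set $F\subseteq[d]$ of *frozen* coordinates and a depth $b_i$ for each $i\in F$. Its *target* is the cell containing $q$ that has depth $b_i$ for $i\in F$ and depth $\tau^*_i$ for $i\notin F$. The state is *good* if:

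- its target is contained in $R^*$, and
- some intersection $W$ of stored boxes marks the target and covers it in every coordinate outside $F$.

The state with $F=\emptyset$ is good, with $W=R^*$. By Lemma 2(4), the target of a good state is marked.

Write $K=[d]\setminus F$. A subscript $K$ restricts a vector or an orthant to these coordinates.

**Lemma 6.** *Let $(F,b)$ be good, let $a$ agree with $b$ on $F$, let $I\subseteq K$, and put $Q=Q_a(q)$.*

1. *If $Q$ is not marked, then $\tau^*_K\notin Z_K(a,K)$.*
2. *If no stored box has pattern $I$ at $Q$, then $\tau^*_K\notin Z_K(a,I)$.*
3. *If some stored box has pattern $I$ at $Q$ and $\tau^*_K\in Z_K(a,K\setminus I)$, then freezing $F\cup I$ at the depths given by $a$ yields a good state.*

*Proof.* Let $G$ be the target of $(F,b)$. If $\tau^*_K\in Z_K(a,K)$, then $Q\supseteq G$, so $Q$ is marked. This proves the first claim.

Since $G\subseteq R^*$, the box $R^*$ covers $Q$ in the coordinates of $F$. If $\tau^*_K\in Z_K(a,I)$, it therefore has pattern $I$ at $Q$. This proves the second claim.

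For the third, let $R$ have pattern $I$ at $Q$, and let $G'$ be the new target. Since $a_i\ge\tau^*_i$ for $i\in I$, we have $G'\subseteq G\subseteq R^*$. We check that $W\cap R$ has the required property, using (1) in each coordinate.

- For $i\in F$ we have $G'_i=G_i=Q_i$. Here $W_i$ ends at $G'_i$, and $R_i$ covers it.
- For $i\in I$ we have $G'_i=Q_i\subseteq G_i$. Here $R_i$ ends at $G'_i$, and $W_i$ covers it.
- For $i\in K\setminus I$ we have $G'_i=G_i\subseteq Q_i$. Here $W_i$ ends at $G'_i$, and both $W_i$ and $R_i$ cover it.

So $W\cap R$ marks $G'$ and covers it outside $F\cup I$. ∎

We can now make one step of the recursion.

**Lemma 7.** *After $L^{O(1)}$ preprocessing independent of the boxes, the following can be done in $O(\log L)$ time. Given a state $(F,b)$ with $F\ne[d]$, produce $O(1)$ states with strictly larger frozen sets, one of which is good if $(F,b)$ is good.*

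*Proof.* Give weight one to each point of $T=\{0,\dots,L\}^K$, and perform $t=\lceil 4d\log_2(L+1)/\delta\rceil$ rounds.

In each round, apply Lemma 4 to the current weights to get $a_K$ and a nonempty $I\subseteq K$. Extend $a_K$ by $b$ and look up $Q_a(q)$. The lookup has one of three outcomes: the cell is unmarked, it is marked with bit $I$ equal to zero, or it is marked with bit $I$ equal to one. Record the orthant named in the corresponding part of Lemma 6, and halve all weights in it.

Each round multiplies the total weight by at most $1-\delta/2$. A point lying in $h$ recorded orthants has final weight $2^{-h}$, so

$$2^{-h}\le (L+1)^d\,2^{-\delta t/2},\qquad\text{and hence}\qquad h\ge\delta t/4.$$

By Lemma 5, we can select $O(1)$ recorded orthants that cover $T$. For each selected orthant that came from the third outcome, output the state described in Lemma 6(3).

Suppose $(F,b)$ is good. Some selected orthant contains $\tau^*_K$. By Lemma 6 it must have come from the third outcome, and its state is good.

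All choices depend only on $F$ and on the sequence of outcomes. We therefore precompute them in a ternary tree of depth $t$ for each $F$. An inner node stores $a_K$ and $I$, and a leaf stores these data for its selected rounds. The trees take $L^{O(1)}$ time and space to build. A query follows one path, in constant time per round. ∎

**Theorem 1.** *A conflict-free family of $n$ boxes can be stored in $O(n\log^dU)+\log^{O(1)}U$ words so that the smallest box containing a query point is found in $O(\log\log U)$ time.*

*Proof.* Start from $F=\emptyset$ and apply Lemma 7 recursively. The depth is at most $d$ and the branching is constant, so the total time is $O(\log L)$.

For every resulting state $([d],b)$, look up $Q_b(q)$ and take its owner if it is marked. All these owners contain $q$. One of the states is good, so its cell is marked and contained in $R^*$, and its owner is $R^*$. We return the owner of least size. The space bound follows from Lemma 2(2). ∎

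For a static program with $N$ classes we can first replace coordinates by their ranks, using a table indexed by classes. Dispatching then takes $O(\log\log n)$ time and $O(N+n\log^d n)$ space.

## 4 Inserting methods

We now insert boxes, assuming that the family stays conflict-free. A batch that takes one conflict-free family to another can always be inserted in this way, in order of increasing size. Until the final smallest box of a point is present, no new box containing that point has been inserted.

The query algorithm stays the same, so we only need to maintain the bits and the owners. We store the boxes in the structure of Lemma 1, representing each by its $2d$ endpoints and its size. The boxes with a given pattern at a given cell form a range, and this range only gains points. Each bit can therefore be a watch. We can also find a box of minimum size containing a given box in $L^{O(1)}$ time, by binary search on the size.

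A single insertion can change many owners. Fortunately, it only needs to take cells from one previous owner.

**Lemma 8.** *Suppose $R$ is inserted, and let $P$ be a previously stored box of minimum size containing $R$. The owners of the previously marked cells remain valid if we transfer to $R$ exactly those cells that are owned by $P$ and contained in $R$.*

*Proof.* Every cell is still contained in its owner. Let $Q$ be a previously marked cell, and suppose that after the insertion the smallest box $R'$ of some $q\in Q$ contains $Q$.

If $R'\ne R$, then $R'$ was already the smallest box of $q$, so it owned $Q$. The cell is not transferred, because otherwise $q\in R\subsetneq P=R'$.

If $R'=R$, let $R''$ be the previous smallest box of $q$. Then $R''\supseteq R\supseteq Q$, so $R''$ owned $Q$. Every old box containing $R$ contains $q$, and hence contains $R''$. Thus $P=R''$, and $Q$ is transferred. ∎

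**Theorem 2.** *A conflict-free family of $n$ boxes can be maintained under insertions with $O(\log\log U)$ worst-case query time, $\log^{O(1)}U$ update time and $(n+1)\log^{O(1)}U$ space. In particular, these bounds hold for unambiguous methods of any constant arity over a fixed hierarchy of at most $U$ classes.*

*Proof.* Keep the cells of each owner in a separate instance of Lemma 1, representing a cell by its endpoints. Each cell points to a record for its set, and the record points to the owner. Owners can thus be read in constant time.

To carry out Lemma 8 we move the smaller part, as in [13]. List the cells of $P$ that are contained in $R$ and those that are not, alternating between the two lists until one ends. Move that part to a new instance, and set the owners in the two records accordingly. If the smaller part has $s$ cells, this takes $(s+1)L^{O(1)}$ time.

Then add $R$ to the structure holding the boxes. For each of the $O(L^d)$ newly marked cells, create its watches and assign it to a box of minimum size containing it.

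To pay for the moves, use the potential $\sum_S|S|\log_2|S|$, summed over the sets of owned cells. Adding a cell raises it by $O(L)$. A split whose smaller part has $s$ cells lowers it by at least $s$. So each insertion causes $L^{O(1)}$ moves in the amortized sense. ∎

## 5 Deleting boxes

From now on the stored boxes are pairwise disjoint, and there is no dummy box.

Once deletions are allowed, we can no longer keep the bits exact. A long box could be inserted and deleted repeatedly, each time changing the bits of many cells along its way. Instead, the bits of a cell will describe only boxes that are old enough, and the query will search for the age of $R^*$ together with its type. As in the logarithmic method [4], ages matter only up to a factor of two.

Time is measured in updates. At time $t$, a box inserted at time $t'$ has *age* $t-t'+1$ and *level* $\lfloor\log_2(t-t'+1)\rfloor$.

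We work in phases. A phase that starts with $n_0$ boxes resets the clock, inserts these boxes into an empty structure, and then lasts for $\lfloor n_0/2\rfloor+1$ further updates. Since $n_0\le U^d$, times have $O(L)$ bits and there are $O(L)$ levels.

We store the present boxes in the structure of Lemma 1, representing each by its endpoints and its insertion time. After every update we *refresh* each present box whose age is a power of two, including a newly inserted box. To refresh a box at time $t$, we do the following for every cell $Q$ that it marks:

- put $Q$ in the dictionary with the *stamp* $s(Q)=t$;
- for each $I\subseteq[d]$, replace bit $I$ of $Q$ by a new watch on the boxes that have pattern $I$ at $Q$ and insertion time at most $t$.

These ranges only lose points, so Lemma 1 applies.

We also keep a dictionary of *tiles*. A tile of a box is a cell that the box both marks and contains, and it points to that box. We add and remove the $O(L^d)$ tiles of a box together with the box.

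Call a cell *$j$-fresh* at time $t$ if it has a stamp and $t-s(Q)<2^j$. Let $j^*$ be the level of $R^*$.

**Lemma 9.** *Suppose $q$ lies in a present box $R^*$, and $Q=Q_a(q)$ is not a tile. Let $I\subseteq[d]$ and $j\ge0$.*

1. *If $Q$ is not $j$-fresh, we cannot have both $\tau^*\in Z(a,[d])$ and $j^*\le j$.*
2. *If $Q$ is $j$-fresh and its bit $I$ is zero, we cannot have both $\tau^*\in Z(a,I)$ and $j^*\ge j$.*
3. *If bit $I$ of $Q$ is one, then $\tau^*\notin Z(a,[d]\setminus I)$.*

*Proof.* Suppose $\tau^*\in Z(a,[d])$ and $j^*\le j$. Then $R^*$ marks $Q$. It was refreshed at age $2^{j^*}$, and its age is now less than $2^{j^*+1}$. So it was refreshed fewer than $2^{j^*}\le2^j$ updates ago, and $Q$ is $j$-fresh. This proves the first claim.

Suppose $Q$ is $j$-fresh and $j^*\ge j$. Then $R^*$ was inserted no later than $t-2^j+1\le s(Q)$. If also $\tau^*\in Z(a,I)$, then $R^*$ lies in the range watched by bit $I$, so that bit is one. This proves the second claim.

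Finally, if bit $I$ is one, some present box $R$ has pattern $I$ at $Q$. If $\tau^*\in Z(a,[d]\setminus I)$, then $R^*$ has the complementary pattern. The two boxes intersect by Lemma 2(3), so $R=R^*$. A box with two complementary patterns at $Q$ both marks and contains $Q$. Then $Q$ is a tile, a contradiction. ∎

**Theorem 3.** *A family of $n$ disjoint boxes can be maintained under insertions and deletions with $O(\log\log U)$ worst-case point location time, $\log^{O(1)}U$ update time and $(n+1)\log^{O(1)}U$ space.*

*Proof.* An update refreshes $O(L)$ boxes, which we find by their insertion times. Each refresh creates $O(L^d)$ watches. By Lemma 1, this costs $L^{O(1)}$ time and space, including all later notifications. Restarting a phase is paid for by the updates of the previous phase, and it discards all outdated cells and watches.

A query maintains a set of candidates for the vector $(\tau^*,-j^*)\in\mathbb Z^{d+1}$. Initially all $O(L^{d+1})$ possible vectors are candidates.

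Apply Lemma 4 to the candidates with unit weights, obtaining an apex $(a,-j)$ and two complementary subsets of $[d+1]$. Let $I$ be the one that does not contain $d+1$. Each of the following conditions then holds for at least a $\delta$ fraction of the candidates $(\tau,-j')$:

- $\tau\in Z(a,[d])$ and $j'\le j$;
- $\tau\in Z(a,I)$ and $j'\ge j$;
- $\tau\in Z(a,[d]\setminus I)$ and $j'\le j$.

If $Q_a(q)$ is a tile, return its box. Otherwise read its stamp and its bit $I$, if they exist. By Lemma 9, this lets us discard one of the three sets of candidates.

The true vector is never discarded. So after $O(\log L)$ steps we have either found $R^*$ or run out of candidates, in which case no box contains $q$. As in Lemma 7, the choices depend only on the previous outcomes. We precompute them in a ternary tree of size $L^{O(1)}$, and each step takes constant time. ∎

## 6 Pointer machine

We now consider $n\ge1$ static disjoint boxes in $\mathbb R^d$. Their endpoints cut each axis into $O(n)$ points and open gaps. Numbering these consecutively puts us in the previous setting with $L=O(\log n)$. One comparison with a stored value decides which half of a dyadic interval contains the query coordinate.

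We create a node for every marked cell. For each coordinate, it stores the value to compare with and pointers to its marked halves. For each pattern, it points to one box with that pattern, if there is any. This takes $O(n\log^d n)$ space.

By Lemma 2(2), if $a'\ge a$ we can walk from $Q_a(q)$ to $Q_{a'}(q)$ in $\sum_i(a'_i-a_i)$ steps, or discover that the latter is unmarked. Starting every lookup at the root would cost $O(\log n\log\log n)$ in total. We avoid this by arranging the lookups so that most walks are short.

Let $k=3^{2^d}$ and let $M$ be a large constant. By enlarging $L$ by a constant factor, we may assume that $L+1$ is a power of $M$. For a power $\ell$ of $M$, a *configuration of scale $\ell$* is a list of $k$ boxes $X_1,\dots,X_k$ in the space of types. Each side of each $X_c$ is declared to be one of two kinds:

- an *active* side has the form $\{r\ell,\dots,(r+1)\ell-1\}$;
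- a *settled* side is disjoint from the sides of all the other boxes in the same coordinate.

For each $X_c$ with lower corner $a$, the configuration includes the node of $Q_a(q)$, or the information that this cell is unmarked.

**Lemma 10.** *Given a configuration of scale $\ell$, in $O(\ell)$ time we can either find $R^*$ or name a box $X_c$ that does not contain $\tau^*$. If $R^*$ does not exist, any $X_c$ may be named.*

*Proof.* If $\ell=1$, any two sides in the same coordinate are disjoint or are the same singleton. The list is therefore sorted, and Lemma 4 gives $A,B,C,I$ and the lower corner $a$ of $B$. If $Q_a(q)$ is unmarked, name $B$. If no box has pattern $I$ there, name $C$. Otherwise test whether the stored box with pattern $I$ contains $q$. If it does not, name $A$. Lemma 2 justifies all three answers.

If $\ell>1$, cut every active side into $M$ equal parts, numbered in increasing order. Each $X_c$ splits into at most $M^d$ *pieces*. Identify a piece with its vector of part numbers, using zero in settled coordinates. Initially all pieces are alive. As long as every $X_c$ has a living piece, we repeat the following steps.

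1. Apply Lemma 3 to the $k$ sets of living pieces, with unit weights.
2. For each $c$ and each active coordinate of $X_c$ in turn, divide the retained pieces into three groups: those with the least part number, those with the greatest, and those strictly between. Keep the largest group.
3. Let $X'_c$ be the bounding box of the pieces kept for $c$. A previously active side stays active if one of the first two groups was kept. All other sides are settled.
4. Walk to the lower corners of the boxes $X'_c$ in $O(\ell)$ steps, and recurse at scale $\ell/M$. If the recursive call names $X'_c$, kill the pieces kept for $c$. If it finds $R^*$, stop.

The boxes $X'_c$ do form a configuration. An active side consists of a single part. A previously settled side stays disjoint from the others. A newly settled side uses only part numbers strictly between two part numbers of its own set. By step 1, every other set lies entirely below or entirely above this range of part numbers. So the side is disjoint from those cut from the same active interval, and it was already disjoint from the rest.

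Each repetition kills at least a $(3k)^{-d}$ fraction of the living pieces of some $X_c$. After at most $k\bigl((3k)^d d\ln M+1\bigr)$ repetitions, some $X_c$ has no living piece, and we name it. For a large enough constant $M$, this number is at most $M/2$. The running time therefore satisfies

$$T(\ell)\le \tfrac M2\,T(\ell/M)+O(\ell),$$

which gives $T(\ell)=O(\ell)$.

No arithmetic is needed. Each recursive call uses only part numbers and the relative order of the sides, which is a constant amount of information. The steps of a walk are counted along precomputed lists of lengths $1,M,M^2,\dots$ ∎

**Theorem 4.** *On a pointer machine, point location among $n$ disjoint boxes in $\mathbb R^d$ can be done in $O(\log n)$ time and $O(n\log^d n)$ space.*

*Proof.* Apply Lemma 10 to $k$ copies of $\{0,\dots,L\}^d$, with all sides active. If it names one of them, no box contains $q$. ∎

## 7 Lower bounds

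Pătraşcu and Thorup [21] proved the following cell-probe bound. For $n$ keys of $2\log_2 n$ bits, stored in $n\log^{O(1)}n$ words of $\Theta(\log n)$ bits, deterministic predecessor queries need $\Omega(\log\log n)$ probes.

Predecessor search is point location among disjoint intervals. Also, a structure with polylogarithmic insertion time yields a static one of near-linear size, by storing the memory cells it writes in a dictionary. So the query times of Theorems 1–3 are optimal for $U=n^2$, already when $d=1$.

The same bound holds for dispatching with two arguments and only $O(n)$ classes. Take a root with $n$ leaf children $u_0,\dots,u_{n-1}$ and a further downward path $v_0,\dots,v_{n-1}$. Represent the key $xn+y$ by the method $(u_x,v_y)$. This program is unambiguous. The call $(u_x,v_y)$ finds the predecessor of $xn+y$ among the keys with the same $x$. If there is none, a table indexed by $x$ supplies the answer.

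Theorem 4 is optimal in query time because a pointer machine must be able to reach $n$ different answers through nodes of constant degree.

Finally, neither restriction on the input can be removed without losing doubly logarithmic time.

- If ambiguous programs are allowed, static dispatching for $d=2$ in near-linear space needs $\Omega(\log n/\log\log n)$ time [15, 20].
- If nested boxes can be both inserted and deleted, the case $d=1$ contains the marked ancestor problem. With polylogarithmic updates, this needs $\Omega(\log n/\log\log n)$ query time [3]. So Theorems 2 and 3 cannot be merged.

## 8 Conclusions

For unambiguous programs under insertions, and for disjoint boxes under all updates, the dimension affects the optimal query time only by a constant factor. We leave three questions open.

1. Can a conflict-free family be maintained under both insertions and deletions with polylogarithmic updates and $O(\log U/\log\log U)$ query time, for every constant $d$?
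2. Can the dynamic structures be stored in linear space?
3. Does Theorem 4 extend to conflict-free families?
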